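\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand\OPT{\mathrm{OPT}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gain}{gain}
\renewcommand{\epsilon}{\varepsilon}
\title{Capacitated Vehicle Routing:\\
Ratio $1+\sqrt2$ in General and Below $2$ for Splittable Demands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a $(1+\sqrt2)$-approximation algorithm for capacitated vehicle routing with
unsplittable demands; the best previous ratio was $5/2$. For unit demands and for
splittable demands, where the best previous ratio was $2$, we give a randomized algorithm
whose ratio is a constant smaller than $2$. Neither result restricts the metric.
\end{abstract}

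\section{Introduction}

\textsc{Capacitated Vehicle Routing} asks for a cheapest set of tours through a depot that
serve all customers in a metric space, where no tour may serve more than one unit of demand.

Partitioning an $\alpha$-approximate traveling salesman tour yields ratio $\alpha+2$
\cite{AG}, and ratio $\alpha+1$ for unit or splittable demands \cite{HR}. Blauth, Traub,
and Vygen \cite{BTV} were the first to lower these bounds by a constant. Recently, Zhao and
Xiao \cite{ZX} used matroid parity to find a better tour to partition. They obtained ratio
$2$ for unit and splittable demands and $2+\ln2+\epsilon$ in general. Wang \cite{W} reduced
the latter to $5/2$. We improve both records.

\begin{theorem}\label{thm:unsplit}
\textsc{Capacitated Vehicle Routing} has a deterministic approximation algorithm with ratio
$1+\sqrt2<2.4143$.
\end{theorem}

\begin{theorem}\label{thm:split}
There is a constant $\epsilon>0$ such that \textsc{Unit-Demand} and \textsc{Splittable
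Capacitated Vehicle Routing} have a randomized polynomial-time algorithm whose solution has
expected cost at most $(2-\epsilon)\OPT$.
\end{theorem}

The constant $\epsilon$ is extremely small. The point of Theorem~\ref{thm:split} is that it
passes $2$, the ratio that the classical analysis gives even with an optimum traveling
salesman tour.

\subsection{Outline}

Both algorithms start from the construction in \cite{ZX}, which covers the customers by
closed walks through the depot. Earlier algorithms concatenate these walks. We keep them
apart, because each starts with a fresh vehicle, and we use rewards to steer one vertex of
each walk, its \emph{top}.

With unsplittable demands, tour partitioning reserves part of every vehicle for a customer
that straddles a cut. On each walk one vehicle does not need its reserve, and we can use it
for the top. Rewarding tops of large demand and matching some large customers in advance
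gives Theorem~\ref{thm:unsplit} (Section~\ref{sec:unsplit}).

For Theorem~\ref{thm:split} we study the case in which ratio $2$ is nearly attained. We
reward tops from a random sample of the demand. A walk with little demand at its top can
then refill another walk, which saves a trip to the depot. If this does not help, almost
every walk essentially consists of two feasible paths that meet near the top
(Section~\ref{sec:twins}). A second computation, with other rewards, shows that these paths
carry about one unit of demand near the top (Section~\ref{sec:flat}). In that case local
exchanges improve the solution, unless the radial lower bound is at most about $\OPT/2$.
Then classical tour partitioning with $\alpha<3/2$ suffices (Section~\ref{sec:final}).

\subsection{Formal problem description}

We are given a set $V$ of $n$ customers, a depot $s$, a semi-metric $c$ on $V\cup\{s\}$, and
demands $d:V\to[0,1]$. A solution is a set of tours through $s$ that visit all customers,
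together with an assignment of each demand to a tour visiting it. The \emph{load} assigned
to a tour must be at most $1$. We minimize total length and denote the optimum by $\OPT$. By
shortcutting, tours may be arbitrary closed walks. In the \textsc{Splittable} variant a
demand may be divided among several tours. In the \textsc{Unit-Demand} variant all demands
are $1/k$ for an integer $k$.

We call $\ell(v):=c(s,v)$ the \emph{height} of $v$. The \emph{radial lower bound}
$R:=\sum_v2d(v)\ell(v)$ is at most $\OPT$, since a tour costs at least twice the height of
each of its customers. To \emph{cut} a walk at $v$ means to insert a round trip from $v$ to
$s$, at cost $2\ell(v)$.

\subsection{Related work}

For unsplittable demands, Friggstad, Mousavi, Rahgoshay, and Salavatipour \cite{FMRS}
obtained ratio $\alpha+1+\ln2+\epsilon$, which was refined in \cite{EW,ZXLP}. The use of a
reserve (their $\delta$-tank lemma) and of a matching of large customers is taken from
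\cite{FMRS}. We discount the matching weights to account for savings that the matching
destroys; Wang \cite{W} adjusts prices in a set packing step for the same purpose.

The strategy of exploiting the structure of nearly tight instances is that of \cite{BTV}.
Joining two tours at their depot edges goes back to Clarke and Wright \cite{CW}. For unit
demands and unbounded capacity, ratios below $2$ were known for special metrics, including
graphic metrics \cite{MZ} and the Euclidean plane, for which there is now an approximation
scheme \cite{FGMRS}.

We use two algorithms as black boxes. Iwata and Kobayashi \cite{IK} solve weighted graphic
matroid parity: given a graph whose edges are grouped into weighted pairs, they find in
polynomial time a minimum-weight set of pairs whose union is a spanning tree of each
component. Karlin, Klein, and Oveis Gharan \cite{KKO} give a deterministic
$\alpha$-approximation algorithm for the metric traveling salesman problem with a constant
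$\alpha<3/2$. From now on $\alpha$ denotes this constant.

\subsection{Review of the matroid parity construction}

\begin{definition}
A \emph{route} $C$ consists of a cycle $B$ through $s$ (the \emph{backbone}), a customer
$t_C$ on $B$ (the \emph{top}), and trees attached to $B$, with edge set $F$. Vertices may be
copies of customers. We identify $C$ with the closed walk that follows $B$ and traverses
each tree depth-first. Put $\ell_C:=\ell(t_C)$ and
\[
\varphi(C):=2c(B)+2c(F)-2\ell_C\ \ge\ c(B)+2c(F)=c(C)\ \ge\ 2\ell_C .
\]
A \emph{cover} is a set of routes with distinct tops that visit all customers. We assign the
demand of each customer to one of its visits.
\end{definition}

The following is due to Zhao and Xiao \cite{ZX} for $\pi=0$. Their proof allows any rewards.

\begin{theorem}\label{thm:cover}
Given rewards $\pi(v)\ge0$ for $v\in V$, one can compute in polynomial time a cover with
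\[
\sum_C\bigl(\varphi(C)-\pi(t_C)\bigr)\ \le\ \sum_Q\bigl(2c(Q)-2\ell(t_Q)-\pi(t_Q)\bigr)
\]
for every partition of $V$ into tours $Q$ and every choice of customers $t_Q$ on $Q$.
\end{theorem}

\begin{proof}
Take two copies $v^-,v^+$ of each customer. Let $G_1,G_2$ be disjoint complete graphs on $s$
and the copies, with parallel edges as needed. Form the following pairs:
\begin{itemize}\itemsep0pt
\item the two occurrences of an edge $xy$ between copies, of weight $2c(x,y)$;
\item the edges $sx,sy$ of $G_1$ for copies $x\ne y$, of weight $2\ell(x)+2\ell(y)$;
\item the edges $sv^-,sv^+$ of $G_2$, of weight $-2\ell(v)-\pi(v)$.
\end{itemize}
In a feasible solution of this parity instance, the pairs of the first kind form a forest on
the copies. Each component has exactly one edge to $s$ in $G_1$ and exactly one in $G_2$.
Hence the chosen pairs of the third kind match the components. Joining matched components by
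$v^-v^+$ and adding their edges to $s$ from $G_1$ gives a route with top $v$. The total
weight is the left-hand side. Conversely, split each $Q$ into paths from $s$ to $t_Q^-$ and
to $t_Q^+$ that visit both copies of every other customer of $Q$. This gives a feasible
solution whose weight is the right-hand side.
\end{proof}

\section{Unsplittable demands}\label{sec:unsplit}

In this section let $r(v):=2\ell(v)$ and
\[
\lambda:=\sqrt2,\qquad \delta:=1-\tfrac1\lambda,\qquad \beta:=\lambda-1,\qquad \mu:=\tfrac17 .
\]
Note that $\lambda\delta=\beta$ and $2-\lambda=2\delta$. We compute exactly in
$\mathbb Q(\sqrt2)$. Call $v$ \emph{large} if $\delta<d(v)\le1-\delta$, and put
\[
w(v):=\min\bigl\{1,\ \lambda\bigl(d(v)+\max\{0,d(v)-\delta\}\bigr)\bigr\}.
\]
Thus $w(v)=1$ if and only if $d(v)\ge\frac12$.

\subsection{Partitioning a route from its top}

Without the last sentence, the next lemma is the $\delta$-tank lemma of \cite{FMRS}.

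\begin{lemma}\label{lem:tank}
The customers assigned to a route $C$ can be served at cost at most
$c(C)+\sum_vw(v)r(v)$, and such tours can be found in polynomial time. If $t$ is a large
customer assigned to $C$, the bound decreases by $\beta r(t)$.
\end{lemma}

\begin{proof}
Serve each $v\ne t$ with $d(v)>\frac12$ by its own tour, at cost $r(v)$. Lay out the
remaining customers $v\neq t$ on a line as consecutive intervals of length $d(v)$, in the
order of $C$, with $t$ at the point $0$. If there is no $t$, put the start of $C$ at $0$.
Let $a$ and $b$ each be uniform in $(0,1/\lambda)$; we couple them below. Place marks at
$-a-j/\lambda$ and $b+j/\lambda$ for $j=0,1,\dots$.

If a mark hits $v$, cut at $v$. If at most $\delta$ of the interval of $v$ lies between $0$
and the mark, assign $v$ to the adjacent piece farther from $0$. Otherwise serve $v$ by its
own tour. The expected cost of these steps for $v$ is $w(v)r(v)$. The central piece has load
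at most $a+b$, not counting $t$, and every other piece has load at most
$\delta+1/\lambda=1$. If there is no $t$, the central load is at most $b$ and we are done.

Otherwise put $z:=1-d(t)$ if $d(t)\le\frac12$, and $z:=\delta$ if $d(t)>\frac12$. Let
$b\equiv z-a\pmod{1/\lambda}$. With probability $\lambda z$ we have $a+b=z$, and $t$ fits
into the central piece. With the remaining probability $a+b=z+1/\lambda$, and we serve $t$
by its own tour. If $d(t)>\frac12$, then $z+1/\lambda=1$, so the central piece is feasible.
The expected cost for $t$ is $(1-\lambda\delta)r(t)$. If $d(t)\le\frac12$, we also cut the
central piece at $t$. The expected cost for $t$ is then
$2(1-\lambda z)r(t)=2\lambda(d(t)-\delta)r(t)$. Both expressions equal $(w(t)-\beta)r(t)$.
There are $O(n)$ different outcomes, and we take the best.
\end{proof}

\subsection{The algorithm (Proof of Theorem~\ref{thm:unsplit})}

Let $M$ be a matching of large customers in which each pair has total demand at most $1$.
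Define a solution $S(M)$ as follows. Serve each pair of $M$ by one tour and set its demands
to zero. Apply Theorem~\ref{thm:cover} with $\pi(v)=\beta r(v)$ for unmatched large
customers and $\pi(v)=0$ otherwise. Assign each top to its own route and apply
Lemma~\ref{lem:tank}, with $t$ the top whenever it is large and unmatched.

We return the cheaper of $S(\emptyset)$ and $S(M^*)$, where $M^*$ has maximum weight for
\[
\gain(u,v):=(w(u)-\mu)r(u)+(w(v)-\mu)r(v)-\bigl(\ell(u)+c(u,v)+\ell(v)\bigr).
\]
Here and below, $w$ refers to the original demands. Let $Q$ range over an optimum solution,
and put $W(Q):=\sum_{v\in Q}w(v)r(v)$. Then
\begin{equation}\label{eq:SM}
c(S(M))\le\sum_Q\Bigl(2c(Q)+W(Q)-\max_{t\in Q}\bigl(r(t)+\pi(t)\bigr)
-\mu\!\!\sum_{v\in Q\text{ matched}}\!\!r(v)\Bigr)-\gain(M).
\end{equation}
Call $Q$ \emph{paired} if it has exactly two large customers and their total demand exceeds
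$\frac34$. Let $\gain_Q$ be the gain of this pair, and $\gain_Q:=0$ for other tours. Then
$\gain(M^*)\ge\sum_Q\gain_Q$.

We average \eqref{eq:SM} for $M=\emptyset$ and $M=M^*$ with weights $1-\beta$ and $\beta$,
and show that each tour contributes at most $(2+\beta)c(Q)$. Fix $Q$ of positive cost and
scale so that $\max_{v\in Q}r(v)=1\le c(Q)$. Let $x$ be the maximum of $r$ over the large
customers of $Q$, or $0$ if there are none. A large customer attaining $x$ is either
unmatched, and then offers $\lambda x$ in the maximum in \eqref{eq:SM}, or it contributes
$\mu x$ to the next term. So the average of these two terms together is at least
\[
K(x):=(1-\beta)\max\{1,\lambda x\}+\beta\max\bigl\{1,\min\{\lambda x,1+\mu x\}\bigr\}.
\]
It suffices to show
\begin{equation}\label{eq:goal}
W(Q)-\beta\gain_Q-\beta c(Q)\ \le\ K(x).
\end{equation}
The function $K$ equals $1$ on $[0,1/\lambda]$ and is concave on $[1/\lambda,1]$, and
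$K(1)=\lambda-\beta(\beta-\mu)>1.301$. Hence a nondecreasing affine function is at most $K$
on $[0,1]$ if this holds at $1/\lambda$ and at $1$.

If $Q$ has no large customer, then $W(Q)\le\lambda=1+\beta$. This also holds if $Q$ has a
customer of demand above $1-\delta$, since then $W(Q)\le1+\lambda\delta$. So
\eqref{eq:goal} holds. Now let $Q$ have $k\in\{1,2,3\}$ large customers, of total demand
$\sigma$. Their weights $w$ sum to at most $\lambda(2\sigma-k\delta)$, and the other weights
sum to at most $\lambda(1-\sigma)$. If $k=1$ and $\sigma>\frac12$, both bounds remain valid
with $\sigma$ replaced by $\frac12$. So we may assume $\sigma\le k/2$.

If $Q$ is not paired, the left-hand side of \eqref{eq:goal} is at most
$\lambda(2\sigma-k\delta)x+\lambda(1-\sigma)-\beta$. At $x=1/\lambda$ this is
$1+\delta(2\sigma-k)\le1$. At $x=1$ it is $1+\lambda(\sigma-k\delta)<1.293$, because
$\sigma-k\delta\le\max\{\frac12-\delta,\frac34-2\delta,1-3\delta\}=\frac12-\delta$.

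If $Q$ is paired, with large customers $u,v$, then
$\gain_Q\ge w(u)r(u)+w(v)r(v)-2\mu x-c(Q)$. So the left-hand side of \eqref{eq:goal} is at
most
\[
\bigl(2\lambda(1-\beta)(\sigma-\delta)+2\beta\mu\bigr)x+\lambda(1-\sigma).
\]
This is affine in $\sigma\in[\frac34,1]$. For $\sigma=\frac34$ and $\sigma=1$, respectively,
it is less than $0.973$ and $0.913$ at $x=1/\lambda$, and less than $1.230$ and $1.290$ at
$x=1$. This proves \eqref{eq:goal} and Theorem~\ref{thm:unsplit}. \qed

\section{Setting up the algorithm for splittable demands}\label{sec:setup}

It suffices to prove Theorem~\ref{thm:split} for splittable demands. Indeed, if all demands
are $1/k$, flow integrality turns a split assignment into an unsplit assignment to the same
tours. We assume $d(V)>1$, as otherwise the $\alpha$-approximate tour is feasible. In the
analysis we scale so that $\OPT=1$.

\paragraph{Demand points.}
We regard the demand of $v$ as an interval of length $d(v)$ of \emph{points}, all located at
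$v$. Let $\Omega$ be the set of all points. For $X\subseteq\Omega$ write $|X|$ for its
measure and $\rad(X):=\int_X2\ell$, so that $\rad(\Omega)=R$. A closed walk $C$ orders the
points assigned to it. Let $x_C(a)$ be the point at \emph{position} $a$ in this order;
positions beyond either end refer to $s$. Cutting at all positions in $a+\mathbb Z$ gives
feasible tours at extra cost
\begin{equation}\label{eq:itp}
F_C(a):=\sum_{j\in\mathbb Z}2\ell(x_C(a+j)),\qquad\text{and}\qquad
\int_0^1F_C(a)\,da=\rad(C).
\end{equation}
To \emph{partition} $C$ means to do this with the best $a$. Likewise, cuts at spacing
$\sigma\le1$ with a uniformly random shift have expected cost $\rad(C)/\sigma$. All
functions of positions that we use are step functions with polynomially many steps, so we
can optimize over positions in polynomial time.

\paragraph{The optimum solution.}
Fix an optimum solution with as few tours $Q$ as possible. Any two tours have total load
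above $1$, so there are at most $2n$. We add $2n$ copies of demand zero of each customer, so
that every tour can have its own copy of its highest customer. Let $p_Q$ be the height of
that customer, and let $\Omega_Q$ be the set of points served by $Q$. Then
$R\le P:=\sum_Q2p_Q\le1$.

\paragraph{Difficult runs.}
Choose a constant $\tau>0$ sufficiently small in terms of $\frac32-\alpha$, and then a
multiple $N$ of $8$ sufficiently large in terms of $\tau$. Put
\[
\eta:=2^{-N/8},\qquad \epsilon_0:=\eta^{160}.
\]
The constants hidden in $O(\cdot)$ are absolute.

Our algorithm constructs several \emph{candidate} solutions, described along the way, and
returns the cheapest. No construction needs the value of $\OPT$. A run is \emph{difficult}
if every candidate costs more than $2-\epsilon_0$. The candidate in Lemma~\ref{lem:center}
uses random choices that affect nothing else; for it, we use the expected cost over these
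choices. \emph{In all lemmas below we assume that the run is difficult.} A statement holds
\emph{with high probability} if the probability of a difficult run in which it fails is
$O(1/N)$.

The first candidate partitions an $\alpha$-approximate traveling salesman tour. The second
partitions the routes from Theorem~\ref{thm:cover} with $\pi=0$, and costs at most
$2-P+R\le2$. Hence in a difficult run
\begin{equation}\label{eq:basic}
R>2-\alpha-\epsilon_0\qquad\text{and}\qquad
P-R=\sum_Q\Bigl(2p_Q(1-|\Omega_Q|)+\int_{\Omega_Q}2(p_Q-\ell)\Bigr)<\epsilon_0 .
\end{equation}

\section{Difficult runs yield twins}\label{sec:twins}

The procedure of this section takes a set $Y\subseteq\Omega$ as input. We will call it
twice.

\subsection{Sampling the tops}

Sample $\lceil N|\Omega|\rceil$ points of $\Omega$ independently and uniformly; their
density is between $N$ and $2N$. Add each sample $u$ as a new customer of demand zero. Give
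it the reward $2\ell(u)\eta^{80}(1+\eta^4)$ if $u\in Y$, and $2\ell(u)\eta^{80}$ otherwise.
All other rewards are zero. Apply Theorem~\ref{thm:cover}, and put
$\Phi:=\sum_C\varphi(C)$. Call a route \emph{sampled} if its top is a sample. Let $L$ be the
sum of $2\ell_C$ over the sampled routes, and $L_Y$ the sum over those with top in $Y$.

Let $L^*$ be the sum of $2p_Q$ over the tours for which $\Omega_Q\cap Y$ contains a sample.
For a given $Q$ this has probability at least $1-e^{-N|\Omega_Q\cap Y|}\ge|\Omega_Q\cap Y|/2$.
So $\mathbb E[L^*]\ge\rad(Y)/2$, and $L^*\le1$ implies
\begin{equation}\label{eq:Lstar}
\Pr\bigl[L^*\ge\rad(Y)/4\bigr]\ge\rad(Y)/4 .
\end{equation}

\begin{lemma}\label{lem:sample}
With high probability, $\Phi\le2-R+O(\eta^{80})$ and
$L+\eta^4L_Y\ge R+\eta^4L^*-O(\eta^8)$.
\end{lemma}

\begin{proof}
Insert each sample into the optimum tour that serves it. Let $t_Q$ be a sample in
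$\Omega_Q\cap Y$ if there is one, otherwise any sample in $\Omega_Q$, and otherwise the copy
of the highest customer. By \eqref{eq:basic}, the sum of $2(p_Q-\ell(u))$ over all $Q$ and
all samples $u\in\Omega_Q$ has expectation at most $2N\epsilon_0$. Tour $Q$ has no sample
with probability at most $e^{-N|\Omega_Q|}\le1-|\Omega_Q|+e^{-N}$. So the sum of $2p_Q$ over
such tours has expectation at most $\epsilon_0+e^{-N}$. By Markov's inequality, with high
probability these sums are $O(N^2\epsilon_0)$ and $O(\eta^8)$. After shortcutting repeated
customers, Theorem~\ref{thm:cover} gives
\[
\Phi-\eta^{80}(L+\eta^4L_Y)\le2-R+O(N^2\epsilon_0)-\eta^{80}\bigl(R+\eta^4L^*-O(\eta^8)\bigr).
\]
The first claim follows from $L_Y\le L\le\Phi$. Partitioning all routes is a candidate, so
$\Phi+R>2-\epsilon_0$. This gives the second claim.
\end{proof}

Put $g_C:=\rad(C)-\min_aF_C(a)\ge0$. The same candidate shows that
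$\sum_Cg_C=O(\eta^{80})$.

\subsection{Routes have demand at their tops}

We apply the next two lemmas to the same cover for both $\gamma=N^{-4}$ and $\gamma=\eta^8$.

\begin{lemma}\label{lem:segment}
We can find numbers $e_C\ge0$ for the sampled routes with the following properties. With
high probability, $\sum_Ce_C=O(N^3\gamma)$. Each $C$ with $e_C<\ell_C$ has an interval $S_C$
of consecutive points on some route, of measure $\gamma^2$, all within distance $e_C$ of
$t_C$. These intervals are disjoint.
\end{lemma}

\begin{proof}
Divide the positions of the $\alpha$-approximate tour into \emph{windows} of measure
$\gamma$, and those of each route into \emph{segments} of measure $\gamma^2$. Pad incomplete
ones with positions at $s$. The \emph{length} of a window or segment is that of the subwalk
it spans.

If another sample lies in the window of $t_C$, set $e_C:=\ell_C$. Otherwise $C$ picks a
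uniformly random position of this window, and $S_C$ is the segment containing the point at
that position. If the position is padding, or another route picks the same segment, set
$e_C:=\ell_C$. Otherwise let $e_C$ be the length of the window plus the length of $S_C$.
Whenever the window or segment contains padding, the sum of the lengths involved is at least
$\ell_C$.

Summed over all samples, the lengths of their windows have expectation $O(N\gamma)$. The
heights of the samples that share a window have expected sum $O(N^2\gamma)$. Now fix the
cover. The routes that pick have disjoint windows, so each segment is picked at most $\gamma$
times in expectation. Hence the lengths of the picked segments, and the heights $\ell_C$ of
routes that pick a common segment, have expected sum $O(\gamma\Phi)=O(\gamma)$. Markov's
inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:center}
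We can find numbers $f_C\ge0$ for the sampled routes such that $\sum_Cf_C=O(N^3\gamma)$ with
high probability, and the following hold.
\begin{enumerate}[(a)]\itemsep0pt
\item We can cut $C$ into feasible tours so that one cut, the \emph{center}, is within
distance $f_C$ of $t_C$, and the other cuts have total cost
$b_C\le2(\rad(C)-2\ell_C+f_C)$.
\item If $f_C<2\ell_C$, the points of $C$ of height at least $\ell_C-f_C/2$ have measure at
least $\gamma^3/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a position $a$ \emph{cheap} if $F_C(a)\le\rad(C)+2g_C/\gamma^3$. By \eqref{eq:itp}, the
other positions have measure at most $\gamma^3/2$ in any unit interval. We set
$f_C:=G_C+4e_C+4g_C/\gamma^3$, where $G_C:=0$ except in the third case below.

If $e_C\ge\ell_C$, partition $C$ and add a cut at $t_C$. If $e_C<\ell_C$ and $S_C$ lies on
$C$, take a cheap position $a$ in $S_C$ as the center and cut at $a+\mathbb Z$. In both
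cases $0\le b_C\le\rad(C)-2\ell_C+f_C$, and (b) is clear.

In the third case $S_C$ lies on another route. Shift positions so that $t_C$ is at $0$. Let
$a\in(-\gamma^3,0)$ and $a'\in(0,\gamma^3)$ be cheap positions of minimum height in these
intervals. Let $m_C$ be twice the smaller of their heights, and put
\[
G_C:=\max\{0,\ 2\ell_C-4e_C-m_C-2g_C/\gamma^3\}.
\]
Then $m_C\ge2\ell_C-f_C$, which gives (b). Cut at the center $t_C$, at $a+1,a+2,\dots$, and
at $a'-1,a'-2,\dots$. This gives $b_C\le2(\rad(C)+2g_C/\gamma^3-m_C)$, and hence (a).

To bound $\sum_CG_C$ we construct a candidate. Make each route a \emph{receiver}
independently with probability $\frac12$. Cut each receiver at spacing $1-2\gamma^3$ with a
random shift. Suppose that $G_C>0$, that $C$ is not a receiver, and that a receiver is cut
at a point $z\in S_C$. For a route with $G_C>0$ this has probability at least $\gamma^2/4$.
Then cut $C$ at $a+\mathbb Z$ and $a'$, or at $a'+\mathbb Z$ and $a$. The cheaper choice
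costs at most $\rad(C)+2g_C/\gamma^3+m_C$. The tour between $a$ and $a'$ consists of two
$s$-$t_C$-walks, each of load at most $\gamma^3$. Replace the two edges $zs$ of the
receiver's cut by two edges $zt_C$, and continue along these walks. This saves at least
$2\ell_C-4e_C$. Each tour of a receiver is extended at most twice and so remains feasible.
Partition all remaining routes. The expected cost is at most
\[
\Phi+\frac R{1-2\gamma^3}-\frac{\gamma^2}4\sum_CG_C .
\]
Since the run is difficult, $\sum_CG_C=O((\gamma^3+\eta^{80})/\gamma^2)=O(\gamma)$.
\end{proof}

\subsection{Twins}

\begin{definition}
A \emph{twin} $T$ is the part of a route $C$ between two cuts, closed through the depot,
together with a center that divides it into two \emph{sides} of load at most $1$. It
inherits $t_T:=t_C$ and $\ell_T:=\ell_C$. We call $\ell_T$ the \emph{weight} of $T$.
\end{definition}

Apply Lemma~\ref{lem:center} with $\gamma=\eta^8$. Make all cuts in (a) except the centers,
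and partition the routes that are not sampled. This leaves one twin for each sampled route,
and feasible tours. Since $b_C\ge0$,
\[
L-O(N^3\eta^8)\ \le\sum_{C\text{ sampled}}\rad(C)\ \le\ R .
\]
Lemma~\ref{lem:sample} gives $L\ge R-O(\eta^4)$. Hence $\sum_Cb_C=O(\eta^4)$, and the routes
that are not sampled have total $\rad$ in $O(\eta^4)$. Let $c_0$ be the total length of the
twins and the feasible tours. Using Lemma~\ref{lem:sample} again, we obtain
\begin{equation}\label{eq:twins}
c_0\le2-R+O(\eta^4),\qquad \Bigl|\sum_T2\ell_T-R\Bigr|=O(\eta^4),\qquad
L_Y\ge L^*-O(N^3\eta^4).
\end{equation}
Thus paying $2\ell_T$ to make each twin feasible gives total cost at most $2+O(\eta^4)$. We
will look for savings relative to this payment.

The \emph{spine} of a twin consists of the backbone of its route and the tree paths from the
backbone to the center and to the two cuts. Put
\[
\xi_T:=\max_{q\text{ on the spine}}\bigl(\ell(q)+c(q,t_T)-\ell_T\bigr),\qquad
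\psi_T(z):=\ell_T-c(t_T,z)\le\ell(z).
\]

\begin{lemma}\label{lem:spine}
There are numbers $\zeta_C\ge0$ with $\sum_C\zeta_C=O(\eta^{80})$ such that the following
holds for every twin $T$ on a route $C$. If the center and the two cuts are each within
distance $h$ of $s$ or of $t_C$, then $\xi_T\le\zeta_C+2h$.
\end{lemma}

\begin{proof}
Let $\zeta':=c(B)-2\ell_C$. Every backbone vertex $p$ satisfies
$\ell(p)+c(p,t_C)\le\ell_C+\zeta'$. Let $\zeta''$ be the largest amount by which a tree path
from a backbone vertex $p$ to a vertex $v$ is longer than $c(p,v)$. Put
$\zeta_C:=\zeta'+\zeta''$. Replacing one copy of that path by the edge $pv$ gives a closed
walk of cost $\varphi(C)-\zeta_C$ on the same vertices. Partitioning these walks is a
candidate, so $\sum_C\zeta_C=O(\eta^{80})$.

If $q$ is on the tree path from $p$ to $v$, then $c(p,q)+c(q,v)\le c(p,v)+\zeta''$.
Considering the walks $s,p,q,v,t_C$ and $s,v,q,p,t_C$, we get
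\[
\ell(q)+c(q,t_C)\le\ell(p)+c(p,t_C)+\zeta''+2\min\{c(v,t_C),\ell(v)\}. \qedhere
\]
\end{proof}

For our twins we can take $h=f_C+b_C$, so $\sum_T\xi_T=O(\eta^4)$.

\begin{lemma}\label{lem:open}
Let $z$ be a point on a side of a twin $T$. At extra cost at most $\psi_T(z)+\xi_T$, we can
split off an $s$-$z$-walk and close the rest of $T$ through the depot. The $s$-$z$-walk
serves only points of that side, including all those between the depot and $z$. This can be
done on both sides at once.
\end{lemma}

\begin{proof}
The twin consists of steps on the spine and of excursions that traverse a subtree twice.
Follow the side from the depot. Let $q$ be the spine vertex at which the excursion containing
$z$ ends, or $q:=z$ if $z$ is on the spine. Split the walk there. Reorder the excursion so
that it ends at $z$, which saves at least $c(q,z)$, and close the rest by the edge $sq$. The
extra cost is at most
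$\ell(q)-c(q,z)\le\ell(q)+c(q,t_T)-c(t_T,z)\le\psi_T(z)+\xi_T$.
\end{proof}

We call this \emph{opening} $T$ at $z$. Opening at $s$ does nothing; note that
$\psi_T(s)=0$.

\subsection{The shape of a twin}

Measure positions on a twin from its center. For an \emph{offset} $\theta\in(0,1)$ put
$y_1(\theta):=x_T(\theta-1)$ and $y_2(\theta):=x_T(\theta)$. Cutting at these two points
gives a middle tour of load at most $1$ and two \emph{outer tours} of loads at most $\theta$
and $1-\theta$.

\begin{lemma}\label{lem:regular}
We can declare twins and offsets \emph{regular} so that the irregular twins have total
weight $O(\eta)$, and each regular twin $T$ has the following properties.
\begin{enumerate}[(a)]\itemsep0pt
\item The irregular offsets have measure at most $\eta$, and their points have $\rad$ in
$O(\eta\ell_T)$.
\item At a regular offset, $\ell(y_j)+c(y_j,t_T)\le(1+\eta)\ell_T$ for $j=1,2$.
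\item At a regular offset,
$(1-\eta)\ell_T\le c(y_1,y_2)\le\ell(y_1)+\ell(y_2)\le(1+\eta)\ell_T$.
\item For all offsets $\theta\le\theta'$ we have
$\ell(y_1(\theta'))+\ell(y_2(\theta))\ge(1-\eta)\ell_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the following operations makes $T$ feasible, at no more than the stated extra cost:
\begin{enumerate}[(i)]\itemsep0pt
\item cut at the center: $2\ell_T+2\xi_T$;
\item cut at $y_1(\theta')$ and $y_2(\theta)$, where $\theta\le\theta'$:
$2\ell(y_1(\theta'))+2\ell(y_2(\theta))$;
\item open at $y_1(\theta)$ and $y_2(\theta)$, and join both to $s$:
$\sum_j(\psi_T(y_j)+\ell(y_j))+2\xi_T$;
\item cut at $y_1(\theta)$ and $y_2(\theta)$, and join the two outer tours:
$\ell(y_1)+\ell(y_2)+c(y_1,y_2)$.
\end{enumerate}
Let $\kappa_T$ be the least of all these bounds. Applying the best operation to each twin is
a candidate, so $\sum_T\kappa_T\ge R-O(\eta^4)$ by \eqref{eq:twins}. The quantities
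\[
A_T:=2\ell_T+2\xi_T-\kappa_T\qquad\text{and}\qquad
B_T(\theta):=2\ell(y_1(\theta))+2\ell(y_2(\theta))-\kappa_T
\]
are nonnegative. By \eqref{eq:itp} and \eqref{eq:twins},
$\sum_T(\xi_T+A_T+\int_0^1B_T)=O(\eta^4)$. Call $T$ regular if its term in this sum is less
than $\eta^3\ell_T$, and call $\theta$ regular if $B_T(\theta)\le\eta^2\ell_T$. Markov's
inequality bounds the irregular weight and measure.

For regular $T$ we have $|\kappa_T-2\ell_T|\le2\eta^3\ell_T$, which gives (d) and the upper
bound in (c). Since (iii) and (iv) are at least $\kappa_T$, we get (b) and the lower bound
in (c). Finally, $\rad(T)\le(2+3\eta^3)\ell_T$, and the regular offsets account for at least
$2(1-\eta)^2\ell_T$ of this.
\end{proof}

A point is \emph{regular} if it is at a regular offset of a regular twin. By the last
estimate and \eqref{eq:twins}, all other points of $\Omega$ together have $\rad$ in
$O(\eta)$.

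Put $\omega:=N^{-12}/4$. Call a regular twin \emph{wide} if the regular offsets that have a
point of height at least $(1-\tau/4)\ell_T$ have measure at least $\omega$.

\begin{lemma}\label{lem:wide}
The twins that are not wide have total weight $O(\tau)$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:center} with $\gamma=N^{-4}$. The routes with $f_C>\tau\ell_C/2$ have
total weight $O(1/(\tau N))$. Every other sampled route of positive weight has points of
height at least $(1-\tau/4)\ell_C$ of measure at least $2\omega$. By
Lemma~\ref{lem:regular}(c), a regular offset has at most one of them. So if the twin is
regular but not wide, the route has irregular points with $\rad$ at least $\omega\ell_C$.
Such twins have total weight $O(\eta/\omega)$.
\end{proof}

\section{Twins carry their demand near the top}\label{sec:flat}

Run the procedure of Section~\ref{sec:twins} with the empty set. Unless stated otherwise,
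twins now come from this first call. The \emph{outer point} of an offset $\theta$ is
$y_1(\theta)$ if $\theta\le\frac12$, and $y_2(\theta)$ otherwise. Its outer tour has load at
most $\frac12$. Let $Y$ be the set of outer points $y$ at regular offsets of wide twins $T$
with
\[
\tau\ell_T\le\ell(y)\le(1-\tau)\ell_T .
\]
Run the procedure a second time, with this set $Y$ and fresh random choices.

\begin{lemma}\label{lem:flat}
Fix an outcome of the first call for which the conclusions of Section~\ref{sec:twins} hold
and $\rad(Y)\ge\tau^3$. Then with probability at least $\tau^3/5$ the run is not difficult.
\end{lemma}

\begin{proof}
The idea is that the second call exhibits much demand on nearly shortest paths from points
$y\in Y$ to the depot. Some of it lies on other twins, and the half-empty outer tour of $y$
can help to serve it.

For each sample $u$ of the second call, multiply $\ell(u)$ by the number of other such
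samples on the same twin of the first call. The sum has expectation $O(N^2)$, so it is at
most $N^3$ with probability $1-O(1/N)$. Then the samples on twins with more than $N^4$
samples have total height at most $1/N$. In view of \eqref{eq:Lstar}, it suffices to derive a
contradiction when this holds, $L^*\ge\tau^3/4$, the run is difficult, and the conclusions of
Section~\ref{sec:twins} hold for the second call.

By \eqref{eq:twins} and Lemma~\ref{lem:regular} for the second call, there is then a set
$Y'\subseteq Y$ of tops of its regular twins with $\sum_{y\in Y'}\ell(y)\ge\tau^3/10$, such
that no twin of the first call contains more than $N^4$ points of $Y'$. For $y\in Y'$ let
$Z_y$ be the set of regular points of the second-call twin with top $y$. These sets are
disjoint, and
\begin{equation}\label{eq:Z}
|Z_y|\le2,\qquad \rad(Z_y)\ge(2-4\eta)\ell(y),\qquad
\ell(z)+c(z,y)\le(1+\eta)\ell(y)\quad(z\in Z_y).
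\end{equation}

\emph{Part of $Z_y$ lies outside the twin $T$ that contains $y$.}
If both points of a regular offset of $T$ were in $Z_y$, then
$\ell(y_1)+\ell(y_2)+c(y_1,y_2)\le2(1+\eta)(1-\tau)\ell_T$, contrary to
Lemma~\ref{lem:regular}(c). So each regular offset contributes at most one point, of height
at most $(1+\eta)\ell(y)$. Since $T$ is wide, regular offsets of measure $\omega$ have one
point too high for $Z_y$ and another of height at most $(\tau/4+\eta)\ell_T\le\ell(y)/2$.
Therefore
\[
\rad(Z_y\cap T)\le\bigl(2-\omega+O(\eta/\tau)\bigr)\ell(y).
\]
Remove from $Z_y$ the points on $T$ and the points of height below $\omega\ell(y)/16$. What
remains has $\rad$ at least $\omega\ell(y)/2$. Let $Z'_y$ consist of the remaining points $z$
that lie on a regular twin $T'$, have $\ell(z)\ge\sqrt\eta\,\ell_{T'}$, and have an offset
$\theta$ such that both $\theta$ and $\theta+\frac12$ (modulo $1$) are regular. The points of
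$\Omega$ that violate these conditions have total $\rad$ in $O(\sqrt\eta)$. Hence
\begin{equation}\label{eq:Zsum}
\sum_{y\in Y'}\rad(Z'_y)\ge\omega\tau^3/25 .
\end{equation}

\emph{Each pair $y\in Y'$, $z\in Z'_y$ gives a saving.}
Let $y$ lie on $T$, and let $z=x_{T'}(a)$. Cut $T$ at both points of the offset of $y$, at
cost at most $2(1+\eta)\ell_T$. Cut $T'$ at $a$ and at one of the two sets
\[
\{a-1,a-2,\dots\}\cup\{a+\tfrac12,a+\tfrac32,\dots\},\qquad
\{a-\tfrac12,a-\tfrac32,\dots\}\cup\{a+1,a+2,\dots\}.
\]
The costs of the two sets add up to $F_{T'}(a)+F_{T'}(a+\frac12)-2\ell(z)$. So the cheaper
one costs at most $2(1+\eta)\ell_{T'}-\ell(z)$. In either case one tour ending at $z$ has
load at most $\frac12$. Join it to the outer tour of $y$, replacing $ys$ and $zs$ by $yz$.
The cut at $a$ and this replacement together cost
$\ell(z)+c(y,z)-\ell(y)\le\eta\ell(y)$, by \eqref{eq:Z}. Relative to
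$2\ell_T+2\ell_{T'}$ we have saved at least
\[
\ell(z)-3\eta\ell_T-2\eta\ell_{T'}\ \ge\ \ell(z)/2,
\]
because $\ell(z)\ge\omega\tau\ell_T/16$ and $\ell(z)\ge\sqrt\eta\,\ell_{T'}$.

\emph{Many savings are compatible.}
Give each pair of twins the value of its best operation of this form. Our candidate performs
the operations of a maximum-value matching and cuts all other twins at their centers. For
each $y\in Y'$ and each $T'$, put the amount $|Z'_y\cap T'|/(4N^4)$ on the pair formed by
$T'$ and the twin of $y$. Each twin receives at most $(2N^4+2)/(4N^4)\le1$ in total. So this
is a fractional matching, and its value is at least $\omega\tau^3/(400N^4)$ by
\eqref{eq:Zsum}. Already the greedy matching attains half of this. The candidate therefore
costs at most $2+O(\eta^4)-\omega\tau^3/(800N^4)<2-\epsilon_0$, a contradiction.
\end{proof}

Call a twin \emph{flat} if its load is at most $1+3\tau$, its points within distance
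$3\tau\ell_T$ of $t_T$ (the \emph{near} points) have measure at least $1-2\tau$, its center
is near, and both sides have load at most $0.55$.

\begin{lemma}\label{lem:trim}
If $\rad(Y)<\tau^3$, we can split the routes into flat twins and feasible tours, of total
length at most $2-\sum_T2\ell_T+O(\tau)$. Moreover, $\sum_T2\ell_T\ge R-O(\tau)$ and
$\sum_T\xi_T=O(\tau)$. All three sums are over the flat twins.
\end{lemma}

\begin{proof}
Wide twins whose points in $Y$ have measure above $\tau$ have total weight at most
$\rad(Y)/(2\tau^2)\le\tau$. Cut these twins, and all that are not wide, at their centers.

Let $T$ be a remaining twin. By Lemma~\ref{lem:regular}(b) and (c), offsets of measure at
least $1-2\tau$ have one near point and one point of height at most $2\tau\ell_T$. Say that
such an offset has type $j$ if $y_j$ is the near point. By Lemma~\ref{lem:regular}(d), all
offsets of type $2$ precede all offsets of type $1$. So we can choose $\theta'$ of type $2$
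and $\theta$ of type $1$ with $\theta-\theta'\le3\tau$. If a type is missing, take
$\theta'=0$ or $\theta=1$ and omit the corresponding cut. Cut at $y_1(\theta')$ and
$y_2(\theta)$, at cost at most $8\tau\ell_T$. The outer tours are feasible. The middle part
has load at most $1+3\tau$ and contains the near points of all offsets of both types. A near
point close to its median is a center that makes it flat. The bounds follow from
\eqref{eq:twins} and Lemmas~\ref{lem:spine} and~\ref{lem:wide}.
\end{proof}

\section{Final result}\label{sec:final}

\subsection{Exchanges between flat twins}

A flat twin exceeds the capacity only slightly, if at all, yet we pay $2\ell_T$ for it. The
optimum solution will show us where to send the excess more cheaply.

\begin{lemma}\label{lem:exchange}
From the output of Lemma~\ref{lem:trim} we can compute a solution of cost at most
$2-(2R-1)/39+O(\tau)$.
\end{lemma}

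\begin{proof}
We define \emph{moves}, each of which makes at most three flat twins feasible. The
\emph{gain} of a move will bound from below its saving relative to $\sum2\ell_T$, up to an
error of $O(\sum(\tau\ell_T+\xi_T))$; both sums are over the twins involved. Note that
cutting a flat twin at a suitable near point gives two feasible tours, one of which has load
at most $0.3$.

A \emph{merge} cuts two twins $T,T'$ in this way and joins the two light tours. Its gain is
$\ell_T+\ell_{T'}-c(t_T,t_{T'})$.

A \emph{repair} opens a twin $T$ at no more than one point per side, so that the remaining
closed walk has load at most $1$. If two walks are split off, both must have load below
$0.1$. Each loose end $z$ then goes to a \emph{partner} $T_z\ne T$: we cut $T_z$ at a near
point and replace one of the two new depot edges by an edge to $z$. This is feasible. A
single walk has load at most $0.55$ and is joined to a tour of load at most $0.3$. For two
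walks we cut the partners at their centers, which also works if the partners coincide. The
depot may be a partner any number of times, with $\psi_s(z):=-\ell(z)$. By
Lemma~\ref{lem:open}, the gain is
\begin{equation}\label{eq:repair}
2\ell_T-\sum_z\bigl(\psi_T(z)-\psi_{T_z}(z)\bigr).
\end{equation}
Alternatively, two loose ends $z,z'$ may be joined to each other, with gain
\begin{equation}\label{eq:self}
2\ell_T-\psi_T(z)-\psi_T(z')-c(z,z').
\end{equation}

There are polynomially many moves. We repeatedly perform a move of largest positive gain
among those on unused twins, and finally cut the unused twins at their centers. The errors
add up to $O(\tau)$. It suffices to exhibit a family of moves of total gain at least
$2R-1-O(\tau)$ in which each twin occurs at most $13$ times. Indeed, each greedy step blocks
at most $39$ moves of that family, none of larger gain.

\emph{Tokens.}
For a flat twin $T$ let $Q_T$ be the optimum tour that serves its center. On each side of
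$T$, take the point closest to the center, in the order of $T$, that is not served by $Q_T$,
if there is one. Opening $T$ at these points leaves only points of $Q_T$, and hence load at
most $1$. If one of the walks split off has load at least $0.1$, opening at its point alone
suffices, and we keep only that point. Call the kept points the \emph{marks} of $T$.

Place a \emph{token} for each center and each mark on the optimum tour that serves it, and
one token at the depot on each tour. For a token $z$ of $T$ put $\psi_z:=\psi_T(z)$; for a
depot token put $\psi_z:=0$. Two consecutive tokens $z,z'$ on a tour form a \emph{gap} of
value $\Delta:=c(z,z')-\psi_z-\psi_{z'}$. Summing around all tours gives
$\sum_z2\psi_z+\sum\Delta\le1$. Since centers are near,
\begin{equation}\label{eq:tokens}
\sum_{\text{marks }z}2\psi_z+\sum_{\text{gaps}}\Delta\ \le\ 1-(1-3\tau)\sum_T2\ell_T .
\end{equation}

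\emph{The family.}
The marks of $T$ are not on $Q_T$. So two tokens of $T$ can be consecutive only if they are
its two marks $z,z'$. In that case we repair $T$ by joining them. By \eqref{eq:self} the gain
is $2\ell_T-2\psi_z-2\psi_{z'}-\Delta$, where $\Delta$ is the value of their gap.

Otherwise we open $T$ at its marks. For each mark $z$ take the adjacent gap of smaller value
$\Delta$, leading to a token $z'$, and let $T_z$ be the twin of $z'$ (or the depot). Then
$-\psi_{T_z}(z)\le c(z,z')-\psi_{z'}=\psi_z+\Delta$. So the term of $z$ in
\eqref{eq:repair} is at most $2\psi_z$ plus the average value of its two gaps.

In total, these repairs gain at least
$\sum_T2\ell_T-\sum_{\text{marks}}2\psi_z-\sum_{\text{gaps}}\chi\Delta$. Here each gap has a
coefficient $\chi\in[0,1]$, and $\chi=1$ for a gap between two tokens of one twin. A gap at
the depot has $\Delta\ge0$. For every gap with $\Delta<0$ between different twins $T,T'$ we
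add their merge to the family. Its gain is at least $-\Delta$ by the triangle inequality. By
\eqref{eq:tokens}, the total gain is now at least
\[
\sum_T2\ell_T-\sum_{\text{marks}}2\psi_z-\sum_{\text{gaps}}\Delta
\ \ge\ (2-3\tau)\sum_T2\ell_T-1\ \ge\ 2R-1-O(\tau).
\]
A twin has at most three tokens and hence at most six gaps. It occurs in its own repair and
in at most two other moves per gap, so at most $13$ times.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:split}}

The solution of Lemma~\ref{lem:exchange} is our last candidate. With probability
$1-O(1/N)$, the first call of Section~\ref{sec:twins} either already shows that the run is
not difficult, or satisfies all conclusions of that section. Consider the second case.

If $\rad(Y)<\tau^3$, then by \eqref{eq:basic} and Lemma~\ref{lem:exchange} the last candidate
costs at most
\[
2-\frac{3-2\alpha-2\epsilon_0}{39}+O(\tau)\ <\ 2-\epsilon_0,
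\]
by the choice of $\tau$ and $N$. So the run is not difficult. If $\rad(Y)\ge\tau^3$,
Lemma~\ref{lem:flat} applies. Altogether, with probability at least $\tau^3/6$ the run is not
difficult. The second candidate always costs at most $2$. Hence the expected cost of the
cheapest candidate is at most $2-\epsilon$, where $\epsilon:=\tau^3\epsilon_0/6$. \qed

\section{Comments on the remaining gaps}

We have not reached ratio $2$ for unsplittable demands. Inequality \eqref{eq:goal} is tight
for two kinds of tours, both of length twice their maximum height. One carries only tiny
demands at that height. The other carries tiny demands of total $\frac12$ there, and one
demand $\frac12$ at $1/\sqrt2$ times that height. Changing $\delta$ makes at least one of
them worse. One might instead try to fill the spare reserve with several small customers.

Our proof of Theorem~\ref{thm:split} gives no numerically meaningful $\epsilon$. It also
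compares with an integral optimum, so it does not address the question on integrality ratios
raised in \cite{BTV}.

\end{document}
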